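\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\emph{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\tq}{\widetilde{q}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\d{{\rm d}}

\begin{document}

\title[2D massive MKG]{Sharp decay and universal asymptotics for the massive Maxwell--Klein--Gordon system in two dimensions}
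\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dong, Guo and Li raised the problem of describing the long-time behavior of the Maxwell--Klein--Gordon system in two space dimensions. We prove that the linear decay rate $t^{-1}$ of the massive scalar field fails for every smooth localized solution with nonzero charge $Q$, whatever its size and without any symmetry. For small rotationally symmetric data, with magnetic field and angular momentum allowed, we find the true behavior. Neutral solutions decay like $t^{-1}$. Charged solutions satisfy $\|\phi(t)\|_{L^\infty}\sim\frac{|Q|}{2\pi}t^{-1}\sqrt{\log t}$ and approach an explicit profile that depends on the data only through $Q$.

The Coulomb force is not integrable in time, so it cannot be absorbed into a phase correction. We construct a gauge and a foliation from the trajectories of particles and antiparticles, and control the resulting two-fluid system by maximum principles.
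\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Model problem and main result}

The massive Maxwell--Klein--Gordon system describes a charged field $\phi:\R^{1+2}\to\mathbb C$ coupled to an electromagnetic potential $A$. With the metric $m=\mathrm{diag}(-1,1,1)$, $D_\alpha=\partial_\alpha+iA_\alpha$ and $F=\d A$, it reads
\begin{equation}\label{eq:MKG}
D^\alpha D_\alpha\phi=\phi,\qquad \partial^\beta F_{\alpha\beta}=J_\alpha:=-\Im(\bar\phi D_\alpha\phi).
\end{equation}
The electric and magnetic fields are $E_j=F_{j0}$ and $B=F_{12}$. The polar components of $E$ are denoted by $E_{\rm rad},E_{\rm ang}$. We fix $t_0\ge2$ and prescribe smooth data
\[
(\phi,D_t\phi,A_j,E_j)(t_0)=(\phi_0,\phi_1,A^{\rm in}_j,E^{\rm in}_j),\qquad \dv E^{\rm in}=\Im(\bar\phi_0\phi_1).
\]
The charge $Q=\int_{\R^2}\Im(\bar\phi D_t\phi)\,\d x$ is conserved. We call the data \emph{localized} if, at $t=t_0$,
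\begin{equation}\label{eq:ext}
\phi=D_t\phi=0,\qquad B=0,\qquad E=\frac{Qx}{2\pi|x|^2}\qquad\text{for }|x|\ge t-1.
\end{equation}
A tail of this size is forced by the Gauss law.

Smooth data of any size give a global smooth solution of \eqref{eq:MKG}, unique up to gauge \cite{Mo,GV}. By finite speed of propagation the tail plays no role in this statement, and \eqref{eq:ext} holds for all $t\ge t_0$.

Below, $\|\cdot\|$ is the $L^2$ norm and $D\phi=(D_t\phi,D_1\phi,D_2\phi)$. Implicit constants may depend on $t_0$.

\begin{theorem}[Arbitrary data]\label{thm:1}
Every solution with smooth localized data has the following properties.
\begin{enumerate}
\item $\sup_{t\ge t_0}\|\phi(t)\|<\infty$ and $\int_{t_0}^\infty\|\phi(t)\|_{L^4}^4\,\frac{\d t}{t}<\infty$.
\item $\|D\phi\|^2+\|B\|^2+\|E_{\rm ang}\|^2=\frac{Q^2}{2\pi}\log t+O(1)$.
\item If $Q\neq0$, then the linear decay rate fails:
\[
\lim_{t\to\infty}\ \sup_{t\le t'\le 2t}t'\|\phi(t')\|_{L^\infty}=\infty.
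\]
\end{enumerate}
\end{theorem}

We call the data \emph{rotationally symmetric} if $A^{\rm in},E^{\rm in}$ are invariant under rotations and, for some $k\in\mathbb Z$, both $\phi_0$ and $\phi_1$ are $e^{ik\theta}$ times a radial function. The Maxwell field of such a solution has a radiating part in general.

\begin{theorem}[Sharp decay]\label{thm:2}
There is $\epsilon_0>0$ with the following property. If the data are smooth, localized and rotationally symmetric, and
\[
\|(\phi_0,\phi_1,A^{\rm in},E^{\rm in})\|_{C^{40}(\R^2)}\le\epsilon\le\epsilon_0,
\]
then
\begin{equation}\label{eq:decay}
|\phi(t,x)|\lesssim\frac{\epsilon+|Q|\sqrt{\log t}}{t},
\end{equation}
and
\begin{equation}\label{eq:limit}
\lim_{t\to\infty}\frac{t}{\sqrt{\log t}}\|\phi(t)\|_{L^\infty}=\frac{|Q|}{2\pi}.
\end{equation}
In particular, $\|\phi(t)\|_{L^\infty}=O(t^{-1})$ if and only if $Q=0$.
\end{theorem}

For such solutions let $A^\perp$ be the angular part of $A$, which determines $B$ and $E_{\rm ang}$. Let $q=2\pi|x|E_{\rm rad}$ be the charge in the disc of radius $|x|$. Inside the light cone we set
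\[
\zeta=\frac{2\pi t}{\sqrt{t^2-|x|^2}\,\log t}.
\]

\begin{theorem}[Universal asymptotics]\label{thm:3}
Under the assumptions of Theorem \ref{thm:2}, the following hold as $t\to\infty$.
\begin{enumerate}
\item The field $A^\perp$ scatters linearly: $\|\partial(A^\perp-A^f)\|\lesssim\epsilon^2t^{-1/4}$ for a free wave $A^f$ of finite energy. Moreover,
\[
\|D\phi(t)\|^2=\frac{Q^2}{2\pi}\log t+O(1).
\]
\item The enclosed charge satisfies
\[
\sup_{|x|<t}\big|q(t,x)-\operatorname{sgn}(Q)\min\{\zeta,|Q|\}\big|\to0.
\]
\item As a function of $\zeta$,
\[
(t^2-|x|^2)\,|\phi(t,x)|^2\log t\ \to\ \mathbf 1_{(0,|Q|)}(\zeta)\qquad\text{in }L^1_{\rm loc}(0,\infty).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The net charge is therefore accelerated to the speed of light, and its Lorentz factors become uniformly distributed over $[1,\frac{|Q|}{2\pi}\log t]$. The energy is drawn from the Coulomb tail. Since $\|D\phi\|\to\infty$, a charged solution does not stay close to any field of bounded energy.
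\end{remark}

\subsection{Relevant results revisited}

In $\R^{1+3}$, small solutions of the massive system were studied by Psarelli \cite{Ps} and Klainerman--Wang--Yang \cite{KWY}. Fang--Wang--Yang \cite{FWY} allowed a large Maxwell field, and Chen \cite{Ch} obtained the asymptotics. There the scalar field decays at the linear rate and scatters after a logarithmic correction of its phase.

In $\R^{1+2}$, global existence for \eqref{eq:MKG} goes back to Moncrief \cite{Mo} and Ginibre--Velo \cite{GV}. We know of no earlier result giving the decay rate or the asymptotics, even under symmetry. Other two-dimensional wave--Klein--Gordon systems are surveyed by Dong--Guo--Li \cite{DGL}. For the Klein--Gordon--Zakharov system they proved that the Klein--Gordon field decays like $t^{-1}$, and that one integral of the data decides between linear and modified scattering. They proposed the Maxwell--Klein--Gordon system as the next problem. Theorem \ref{thm:1} shows that the analogue of their decay estimate is false. Theorem \ref{thm:2} gives a dichotomy in which the decay rate itself changes.

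Related effects are known in kinetic theory. Dolbeault--Rein \cite{DR} used time-dependent rescalings and Lyapunov functionals to study dispersion in Coulomb systems. Ben-Artzi--Morisse--Pankavich \cite{BMP} found the sharp growth of particle momenta for radial solutions of the planar Vlasov--Poisson system and of its relativistic version. A limiting profile that forgets the data also occurs for the logarithmic Schr\"odinger equation \cite{CG}. The space-time bound in Theorem \ref{thm:1}(i) is of the type introduced by Nakanishi \cite{Na}.

\subsection{Key ingredients and structure of proof}

We start from the hyperboloids $\tau=\sqrt{t^2-|x|^2}$ of Klainerman \cite{Kl}. In the time $\log\tau$, the system becomes a semiclassical problem on the hyperbolic plane, with Planck constant $\tau^{-1}$ and with friction. The friction brings the charges to rest. Under linear decay, no nonzero charge density can be at rest in its own field. This is the proof of Theorem \ref{thm:1}(iii). The other two theorems rest on two ideas.

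\medskip\noindent
\textbf{Main idea 1: A gauge built from the Lorentz force.}
Let $U_\pm$ be the velocity fields of irrotational dusts of charge $\pm1$ moving in the radial electric field. Then $U_++U_-$ is closed, and $\frac12(U_--U_+)$ is a potential for that field. We use the first to define a time function $T$, and the second as our gauge. In this frame the two halves of $\phi$ oscillate like $e^{\pm iT}$. Hence the large phases never meet a spatial derivative, and the energy estimates lose only a small power of $T$.

Moving a long-range interaction into an exact eikonal phase is in the spirit of Grenier \cite{Gr}. The finite-time semiclassical limit to a single charged dust was justified by Salvi \cite{Sa}. Here we need two phases at once, for all time.

\medskip\noindent
\textbf{Main idea 2: A barrier that depends on the field.}
After a normal form \cite{Sh}, the densities $\rho_\pm$ of the two halves obey a damped two-fluid system. In the time $s=\log T$ and the hyperbolic area $a$, its leading part is
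\[
\partial_s\rho_\pm\pm\partial_a(q\rho_\pm)=0,\qquad \partial_aq=\rho_+-\rho_-.
\]
Smallness of the data only rescales time in this system, so it is never perturbative. We control the full system by an invariant region for the densities and the divergences of the velocities. These are the variables of the critical threshold theory of \cite{ELT}, but our region depends on the solution through $q$. It confines the charges whose sign is opposite to that of $Q$. For $Q>0$, what is left far from the axis is the Burgers equation $\partial_sq+q\partial_aq=0$, and the profile in Theorem \ref{thm:3} is its rarefaction wave.

\subsection{Comparison with other spacetime dimensions}

In $\R^{1+d}$ a dispersing charge exerts a force of size $t^{1-d}$. For $d=3$ this force is integrable, so momenta converge and only the phase needs a correction. For $d=2$ the momenta drift logarithmically, and the amplitude is transported as well.

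\subsection{Perspectives}

We do not prove the upper bound \eqref{eq:decay} without symmetry. Symmetry lets us bound the gradient of the electric field by the supremum of the charge density (Lemma \ref{lem:radial}), and it underlies the maximum principles of Section \ref{sec:point}. It also remains open whether Theorem \ref{thm:3} holds for large data, and whether neutral solutions scatter after a correction of phase.

\subsection{Organisation}

Section \ref{sec:pre} contains the basic identities, and Section \ref{sec:large} proves Theorem \ref{thm:1}. The gauge is constructed in Section \ref{sec:gauge}. Sections \ref{sec:energy} and \ref{sec:point} carry out a bootstrap argument. Theorems \ref{thm:2} and \ref{thm:3} are proved in Section \ref{sec:asym}.

\section{Preliminaries}\label{sec:pre}

\subsection{Hyperboloidal setting}

Let $(\Hy,g)$ be the unit hyperboloid, with geodesic polar coordinates $(r,\theta)$ and area element $\d y$. Inside the light cone we write $(t,x)=\tau y$ with $y\in\Hy$, so that $m=-\d\tau^2+\tau^2g$. We set
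\[
\lambda=\log\tau,\qquad \gamma=\cosh r=t/\tau,\qquad a=2\pi(\gamma-1).
\]
Then $\d x\,\d t=\tau^3\d\lambda\,\d y$, and $a$ is the area of the geodesic disc of radius $r$. We call $\{|x|\ge t-1\}$ the \emph{exterior region}. Outside it, and hence on the support of $\phi$,
\begin{equation}\label{eq:supp}
\tau^2\ge 2t-1\ge t,\qquad \gamma\le\tau.
\end{equation}

From now on $\nabla,\dv,\Delta$ refer to $g$, and we identify vectors and $1$-forms on $\Hy$. We write $(\star Y)_i=\varepsilon_{ik}Y^k$, where $\varepsilon$ is the area form, and $\curl=\dv\star$. Define
\[
u=\tau\phi,\quad v=D_\tau u,\quad w_i=\tau^{-1}D_iu,\quad F=\fe\wedge\d\tau+\tau\fb\,\varepsilon,
\]
\[
\varrho=\Im(\bar uv),\qquad j=-\Im(\bar uw),\qquad P=-\Re(\bar vw).
\]
In these variables, \eqref{eq:MKG} and $\d F=0$ become
\begin{gather}
D_\tau^2u-\tau^{-2}D^iD_iu+u=0,\label{eq:KGH}\\
\dv\fe=\varrho,\qquad \partial_\lambda\fe=\star\nabla\fb-j,\qquad \partial_\lambda\fb+\fb=-\curl\fe.\label{eq:MaxH}
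\end{gather}
In the exterior region, $\fb=0$ and $\fe=Q(2\pi\sinh r)^{-1}\d r$. This field is square integrable at infinity on $\Hy$.

\begin{lemma}\label{lem:id}
Let $\mathfrak h=\frac12(|u|^2+|v|^2+|w|^2+|\fe|^2+\fb^2)$ and $\mathcal L=|v|^2-|u|^2-|w|^2$. Then
\begin{gather}
\partial_\lambda\mathfrak h+\dv(P+\fb\star\fe)=-|w|^2-\fb^2,\label{eq:en}\\
\partial_\lambda P+P+\dv\Re(\bar w\otimes w)+\tfrac12\nabla\mathcal L=\varrho\fe+\fb\star j,\label{eq:mom}\\
\mathcal L=\tau^{-1}\big(\partial_\lambda\Re(\bar uv)-\dv\Re(\bar uw)\big).\label{eq:lag}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:KGH} and $[D_\alpha,D_\beta]=iF_{\alpha\beta}$,
\begin{gather*}
D_\lambda u=\tau v,\qquad D_\lambda v=D^iw_i-\tau u,\\
D_\lambda w_i=-w_i+D_iv-i\fe_iu,\qquad D_kw_i-D_iw_k=i\fb\varepsilon_{ki}u.
\end{gather*}
Differentiate $\mathfrak h$, $P$ and $\Re(\bar uv)$, and insert these relations and \eqref{eq:MaxH}.
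\end{proof}

\subsection{Sobolev-type inequalities}

Since $\Hy$ is homogeneous, a covering by unit balls gives the Sobolev embeddings, the Moser estimate for compositions, and
\begin{equation}\label{eq:moser}
\|\nabla^iY\otimes\nabla^lZ\|\lesssim\|Y\|_{L^\infty}\|Z\|_{H^{i+l}}+\|Y\|_{H^{i+l}}\|Z\|_{L^\infty}.
\end{equation}
For scalar functions we also use the standard bounds $-\Delta\ge\frac14$ and $\|Y\|_{L^4}^2\lesssim\|Y\|\|\nabla Y\|$.

\begin{lemma}\label{lem:radial}
Let $Y=Y_r(r)\partial_r$ be a smooth vector field. Then $\dv Y=\partial_a(Y\cdot\nabla a)$. The tensor $\nabla Y$ is symmetric, with eigenvalues $Y_r\coth r$ and $\dv Y-Y_r\coth r$. Moreover,
\[
|Y|\le|Y_r|\coth r\le\frac{|Y\cdot\nabla a|}{a}\le2|\nabla Y|,\qquad \|Y\|_{H^{N+1}}\lesssim_N\|\dv Y\|_{H^N}.
\]
\end{lemma}

\begin{proof}
The pointwise statements follow in polar coordinates from $Y\cdot\nabla a=aY_r\coth(r/2)$. Since $a^{-1}Y\cdot\nabla a$ is the mean of $\dv Y$ over $[0,a]$, Hardy's inequality gives $\|Y\|\le2\|\dv Y\|$. Higher derivatives are controlled by elliptic regularity, because $\curl Y=0$.
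\end{proof}

\section{Solutions of arbitrary size}\label{sec:large}

In this section constants may depend on the solution. Integrating \eqref{eq:en} gives
\begin{equation}\label{eq:diss}
\sup_{\lambda\ge\log t_0}\int_\Hy\mathfrak h\,\d y+\int_{\log t_0}^\infty\int_\Hy(|w|^2+\fb^2)\,\d y\,\d\lambda<\infty.
\end{equation}

\begin{lemma}[Linear decay forces neutrality]\label{lem:neutral}
Let $\lambda_\nu\to\infty$. Write $u_\nu(\lambda,y)=u(\lambda_\nu+\lambda,y)$, and likewise for the other fields. If $u_\nu$ is uniformly bounded on an open set $\Omega\subset\R\times\Hy$, then $j_\nu\to0$ strongly and $\varrho_\nu\to0$ weakly in $L^2_{\rm loc}(\Omega)$.
\end{lemma}

\begin{proof}
All spaces are local on $\Omega$. By \eqref{eq:diss}, the fields $w_\nu,\fb_\nu,j_\nu$ tend to zero in $L^2$, and $v_\nu,\fe_\nu,\varrho_\nu$ are bounded in $L^2$. Pass to a subsequence with $\fe_\nu\rightharpoonup\fe_\infty$ and $\varrho_\nu\rightharpoonup\varrho_\infty$.

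By \eqref{eq:MaxH} and Rellich's theorem,
\[
(\partial_\lambda\fe_\nu,\curl\fe_\nu,\dv\fe_\nu)\to(0,0,\varrho_\infty)\quad\text{strongly in }H^{-1}.
\]
The operator $(\partial_\lambda,\curl,\dv)$ has injective symbol in the three variables $(\lambda,y)$. Elliptic estimates therefore show that $\fe_\nu\to\fe_\infty$ strongly in $L^2$, and that $\fe_\infty\in H^1$.

By \eqref{eq:lag}, $\mathcal L_\nu\to0$ in distributions. The terms $P_\nu$, $\bar w_\nu\otimes w_\nu$ and $\fb_\nu\star j_\nu$ tend to zero in $L^1$. Passing to the limit in \eqref{eq:mom}, we find $\varrho_\infty\fe_\infty=0$. On the other hand, the gradient of an $H^1$ field vanishes almost everywhere on its zero set, so $\varrho_\infty=\dv\fe_\infty=0$ almost everywhere on $\{\fe_\infty=0\}$. Hence $\varrho_\infty=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
\textbf{Parts (i) and (ii).}
Integrate \eqref{eq:en} over the region $\log t_0\le\lambda\le\log(t/\gamma)$. Its upper boundary is a slice of constant $t$, on which $\d y=\gamma\tau^{-2}\d x$. The flux through this slice has density
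\[
\mathfrak h+(P+\fb\star\fe)_r\tanh r\ge\tfrac12(|u|^2+\fe_r^2).
\]
Since $\fe_r=\tau E_{\rm rad}$, we obtain from \eqref{eq:supp} that
\begin{equation}\label{eq:flux}
\sup_t\int_{|x|\le t-1}(|\phi|^2+E_{\rm rad}^2)\,\d x<\infty.
\end{equation}
The diamagnetic inequality gives $\|u\|_{L^4(\Hy)}^4\lesssim\tau^2\|u\|^2\|w\|^2$. Hence
\[
\iint_{\tau\ge t_0}\tau^{-1}|\phi|^4\,\d x\,\d t=\iint_{\tau\ge t_0}\tau^{-2}|u|^4\,\d y\,\d\lambda<\infty
\]
by \eqref{eq:diss}. As $\tau\le t$, this proves (i).

The usual energy in a disc $\{|x|\le R\}$ is conserved for $t\le R$, since its flux vanishes in the exterior region. Thus
\[
\int_{|x|\le t-1}\big(|D\phi|^2+|\phi|^2+|E|^2+B^2\big)\,\d x+\frac{Q^2}{2\pi}\log\frac{R}{t-1}
\]
does not depend on $t$. Together with \eqref{eq:flux}, this proves (ii).

\textbf{Part (iii).}
Suppose that $t|\phi|\le C$ on $[t_\nu,2t_\nu]\times\R^2$ for some sequence $t_\nu\to\infty$. Take $\lambda_\nu=\log t_\nu$ and $\Omega=\{0<\lambda+\log\gamma<\log2\}$. Then $|u_\nu|\le C/\gamma$ on $\Omega$. Since $\tau^2J^0=\gamma\varrho+j_r\sinh r$, conservation of charge gives
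\[
Q\log2=\int_{t_\nu}^{2t_\nu}\int_{\R^2}J^0\,\d x\,\frac{\d t}{t}=\iint_\Omega\big(\varrho_\nu+j_{\nu,r}\tanh r\big)\,\d y\,\d\lambda.
\]
The set $\Omega\cap\{R\le\gamma\le2R\}$ has measure $O(R)$ and lies in a slab of width $\log4$ in $\lambda$. By \eqref{eq:supp}, \eqref{eq:diss} and the Cauchy--Schwarz inequality, it contributes $O(R^{-1/2})$, uniformly for large $\nu$. These bounds are summable over dyadic $R$. For fixed $R$ the contribution tends to zero by Lemma \ref{lem:neutral}. Hence $Q=0$.
\end{proof}

\section{A gauge adapted to the Lorentz force}\label{sec:gauge}

From now on the assumptions of Theorem \ref{thm:2} are in force. Replacing $(\phi,A)$ by $(\bar\phi,-A)$ if necessary, we assume $0\le Q\lesssim\epsilon^2$. In the Lorenz gauge \eqref{eq:MKG} is a semilinear wave system. So the solution inherits the symmetry, and it is $O(\epsilon)$ in $C^{35}$ on any fixed compact set. By \eqref{eq:supp}, it remains to study the region $\tau\ge t_0$.

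\subsection{Splitting of the Maxwell field}

A rotation invariant $1$-form splits into parts that are even and odd under a reflection of the plane. The odd part, marked by $\perp$, is its $\d\theta$ component. This splitting is bounded on all Sobolev spaces and commutes with the Maxwell equations. We have
\[
F=\cE\wedge\d\tau+\d A^\perp,\qquad \cE=\frac{q}{2\pi\sinh r}\,\d r,\qquad A^\perp=\tau X,
\]
where $X$ is an angular vector field on $\Hy$.

As a vector in $\R^{1+2}$, the field $X$ has the Cartesian components $(0,A_1^\perp,A_2^\perp)$. Its covariant and componentwise Sobolev norms on $\Hy$ are equivalent, because on $\{r\ge1\}$ the unit angular vector has bounded derivatives in both senses. Since $A^\perp$ is divergence free, we have componentwise
\begin{equation}\label{eq:XH}
-\tau^2\Box X=(\partial_\lambda^2+\partial_\lambda-\Delta)X=\cG:=-|u|^2X-\tau^{-1}\Im(\bar u\nabla u)^\perp.
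\end{equation}
In the exterior region $A^\perp$ is a constant multiple of $\d\theta$, with a constant of size $O(\epsilon)$.

\subsection{The foliation and the gauge}

Let $p_\pm$ be the radial vector fields on $\Hy$ that solve
\begin{equation}\label{eq:dust}
\omega_\pm\partial_\lambda p_\pm+\nabla_{p_\pm}p_\pm=\omega_\pm(\pm\cE-p_\pm),\qquad p_\pm|_{\tau=t_0}=\pm\cE,
\end{equation}
where $\omega_\pm=(1+|p_\pm|^2)^{1/2}$. For any pair $Y_\pm$ we write
\[
Y_0=\tfrac12(Y_++Y_-),\qquad Y_1=\tfrac12(Y_+-Y_-).
\]

The forms $U_\pm=-\omega_\pm\d\tau+\tau p_\pm$ satisfy $m(U_\pm,U_\pm)=-1$. Radial fields are closed, so $\nabla_{p_\pm}p_\pm=\omega_\pm\nabla\omega_\pm$. Therefore \eqref{eq:dust} says that $\d U_\pm=\mp\cE\wedge\d\tau$. In particular $U_0$ is closed, and its restriction to $\{\tau=t_0\}$ vanishes. Hence there is a function $T$ with
\[
\d T=-U_0=\omega_0\,\d\tau-\tau p_0,\qquad T|_{\tau=t_0}=t_0.
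\]
Since $\d(-U_1)=\cE\wedge\d\tau$, a radial gauge transformation achieves
\[
A=-U_1+\tau X.
\]
The two normalizations of $U_\pm$ give the relations on which the method rests:
\begin{equation}\label{eq:key}
m(\d T,A)=0,\qquad 1+m(A,A)=\mu^2+|X|^2,
\end{equation}
where $\mu^2=-m(\d T,\d T)=\omega_0^2-|p_0|^2$.

We use $(T,y)$ as coordinates. From now on $\nabla$ is taken at fixed $T$, and a dot denotes $\partial_T$. Set
\begin{gather*}
s=\log T,\qquad s_0=\log t_0,\qquad \tau=Te^f,\qquad \sP=(p_+,p_-,f),\\
\kappa=e^f\mu^2,\qquad n=\mu^2/\omega_0,\qquad c_1=e^{-2f}\mu^{-2},\qquad V_\pm=p_\pm/\kappa,\\
\cD_\pm=\partial_s+\nabla_{V_\pm},\qquad h_\pm=\cD_\pm\log n+\dv V_\pm,\qquad L_\pm=2V_\pm\cdot\nabla+h_\pm.
\end{gather*}
We call a tensor \emph{admissible} if it is a smooth function of $(\sP,\nabla\sP,\cE)$ that vanishes at the origin.

\begin{lemma}[Equations in the new frame]\label{lem:frame}
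We have
\begin{gather}
\cD_\pm p_\pm=\frac{\omega_\pm}{\kappa}(\pm\cE-p_\pm),\qquad \partial_se^f+e^f=\frac1{\omega_0},\qquad \nabla f=\frac{p_0}{\omega_0},\label{eq:P}\\
\dv\cE=n\Im\big(\bar u(\dot u+T^{-1}V_0\cdot\nabla u)\big),\label{eq:Gauss}\\
\partial_s\cE=-nV_0\Im(\bar u\dot u)-nV_1|u|^2+T^{-1}nc_1\Im(\bar u\partial_ru)\partial_r,\label{eq:Amp}\\
\partial_s^2X+\partial_sX+2V_0\cdot\nabla\partial_sX-c_1\Delta X=c_3\partial_sX+c_4\cdot\nabla X+c_1\cG,\label{eq:X}\\
\ddot u+u+T^{-1}(L_0\dot u+iL_1u)=\cS,\label{eq:u}
\end{gather}
where
\[
\cS=T^{-2}(c_1\Delta u+c_2\cdot\nabla u)+\frac{2i}{\kappa T}X\cdot\nabla u-\mu^{-2}|X|^2u.
\]
The tensors $\partial_s\sP$, $h_\pm$, $c_2$, $c_3$, $c_4$ are admissible.
\end{lemma}

\begin{proof}
The transport operator in \eqref{eq:dust} is $\tau U_\pm$, and $\tau U_\pm(s)=\kappa$. This gives the first equation in \eqref{eq:P}. The other two restate the formula for $\d T$. They show that $\partial_s\sP$ is admissible.

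In the coordinates $(T,y)$ we have $\d\tau\,\d y=\omega_0^{-1}\d T\,\d y$ and
\begin{gather*}
\omega_0^{-1}(m^{TT},m^{Ti},m^{il})=(-n,\,-T^{-1}nV_0^i,\,T^{-2}nc_1g^{il}),\\
A^T=0,\qquad \omega_0^{-1}A^i=-T^{-1}n(V_1-\kappa^{-1}X)^i.
\end{gather*}
The even part of $F$ has components $F^{Ti}=\omega_0\tau^{-2}\cE^i$ and $F^{il}=0$. So the even Maxwell equations are $\dv\cE=\omega_0^{-1}\tau^2J^T$ and $\partial_T\cE^r=-\omega_0^{-1}\tau^2J^r$, where
\[
\tau^2J^\alpha=-m^{\alpha\beta}\Im(\bar u\partial_\beta u)-A^\alpha|u|^2.
\]
These are \eqref{eq:Gauss} and \eqref{eq:Amp}. Writing $\Box$ in divergence form with the density $\tau^2\omega_0^{-1}$ turns \eqref{eq:XH} into \eqref{eq:X}.

Equation \eqref{eq:KGH} is $D_\alpha(m^{\alpha\beta}D_\beta u)=u$, with the divergence taken with respect to $\d\tau\,\d y$. By \eqref{eq:key} it becomes
\begin{multline*}
\partial_T(n\dot u)+\partial_T(T^{-1}nV_0\cdot\nabla u)+T^{-1}\dv(nV_0\dot u)-T^{-2}\dv(nc_1\nabla u)\\
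+iT^{-1}\big(2n(V_1-\kappa^{-1}X)\cdot\nabla u+u\dv(nV_1)\big)+n(1+\mu^{-2}|X|^2)u=0.
\end{multline*}
Dividing by $n$ gives \eqref{eq:u}, with $nc_2=\nabla(nc_1)-\partial_s(nV_0)+nV_0$.
\end{proof}

\subsection{Bootstrap assumptions}

Let $\epsilon\ll\delta\ll1$. We assume that the construction above is defined for $s\in[s_0,s_*)$, and that on this interval
\begin{equation}\label{eq:BA}
\begin{aligned}
|\sP|+|\nabla\sP|+|\cE|+|\nabla\cE|&\le\delta,\\
\gamma^{1/2}|u|+|\dot u|+T^{-1}|\nabla u|&\le\delta,\\
T^{31/32}|X|+|\partial_sX|+|\nabla X|&\le\delta.
\end{aligned}
\end{equation}
Constants below are independent of $\delta$, $\epsilon$ and $s_*$.

The field $\cE$ is already known to be smooth for all times, so \eqref{eq:dust} is solved by characteristics. By \eqref{eq:ext}, the fields $p_\pm$ and all their derivatives are $O(\gamma^{-1})$ on compact time intervals. The characteristics are timelike and the level sets of $T$ are spacelike. Hence the construction can be continued as long as $p_\pm$ and $\nabla p_\pm$ stay small. To reach $s_*=\infty$ it therefore suffices to replace $\delta$ by $C\epsilon$ in \eqref{eq:BA}.

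\section{Energy estimates and normal form}\label{sec:energy}

\subsection{Energy bounds}

Let $N=30$ and
\[
\cN=\|\sP\|_{H^{N+1}}+\|(u,\dot u,T^{-1}\nabla u)\|_{H^N}+\|X\|_{H^{N+1}}+\|\partial_sX\|_{H^N}.
\]
On the initial hyperboloid, $f=0$, $-U_1=-t_0\cE$ and $\dot u=\omega_0^{-1}D_\tau u$. So the local bounds and \eqref{eq:ext} give $\cN(s_0)\lesssim\epsilon$.

\begin{proposition}\label{prop:energy}
Under \eqref{eq:BA}, we have $\cN+\|\cE\|_{H^{N+1}}\lesssim\epsilon T^{C\delta}$.
\end{proposition}

\begin{proof}
\textbf{Step 1: $\cE$ and $\sP$.}
Lemma \ref{lem:radial}, \eqref{eq:Gauss} and \eqref{eq:moser} give $\|\cE\|_{H^{N+1}}\lesssim\delta\cN$. Consequently, admissible tensors are $O(\delta)$ in $L^\infty$ and $O(\cN)$ in $H^N$. By \eqref{eq:P}, both $\cD_\pm p_\pm+p_\pm$ and $\partial_sf+f$ are $O(\delta\cN)$ in $H^{N+1}$. The energy estimate for transport equations yields
\[
\partial_s\|\sP\|_{H^{N+1}}^2\le C\delta\cN^2.
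\]

\textbf{Step 2: $X$.}
Apply $\Delta^{N/2}$ to the components of \eqref{eq:X}, and put $Y=\Delta^{N/2}X$. By \eqref{eq:moser}, the commutators and the right-hand side are $O(\delta\cN)$ in $L^2$. The term $\partial_sY$ has a favorable sign, so
\[
\partial_s\int_\Hy\big(|\partial_sY|^2+c_1|\nabla Y|^2\big)\,\d y\le C\delta\cN^2.
\]
Since $-\Delta\ge\frac14$, this energy is equivalent to $\|X\|^2_{H^{N+1}}+\|\partial_sX\|^2_{H^N}$.

\textbf{Step 3: $u$.}
We first bound the last term of $\cS$. On a unit ball $\mathcal B$,
\begin{gather*}
\|\mu^{-2}|X|^2u\|_{H^N(\mathcal B)}\lesssim\|X\|_{L^\infty}^2\|\mu^{-2}u\|_{H^N(\mathcal B)}+\|X\|_{L^\infty}\|u\|_{L^\infty(\mathcal B)}\|X\|_{H^N(\mathcal B)},\\
\|X\|_{H^N(\mathcal B)}\lesssim T^{-1/32}\|X\|_{H^{N+1}(\mathcal B)}+T^{30/32}\|X\|_{L^\infty}.
\end{gather*}
We use $\|u\|_{L^\infty(\mathcal B)}\lesssim\min\{\delta,\|u\|_{H^2(\mathcal B)}\}$ and sum the squares over a covering. This gives $\|\mu^{-2}|X|^2u\|_{H^N}\lesssim\delta T^{-1}\cN$.

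Let $W=V_1-\kappa^{-1}X$, and let $Z=\nabla^lu$ with $l\le N$. Then
\[
\ddot Z+Z+\frac2T\nabla_{V_0}\dot Z+\frac{2i}T\nabla_WZ-\frac{c_1}{T^2}\Delta Z=\mathcal F_l,\qquad \|\mathcal F_l\|\lesssim\Big(\frac\delta T+\frac1{T^2}\Big)\cN.
\]
Indeed, $T^{-2}[\nabla^l,\Delta]u$ contains at most $l$ derivatives of $u$ and accounts for the term $T^{-2}\cN$. Every other term not yet treated is $T^{-1}$ times a product covered by \eqref{eq:moser}, with at most $N$ derivatives in total. One factor is admissible or is $W$ or $\nabla W$. The other is $u$, $\dot u$ or $T^{-1}\nabla u$.

Consider
\[
\mathbb E_l=\int_\Hy\Big(|\dot Z|^2+|Z|^2+\frac{c_1}{T^2}|\nabla Z|^2+\frac2T\Re(i\nabla_WZ\cdot\bar Z)\Big)\d y.
\]
Since $|W|\lesssim\delta$, this is equivalent to $\|(Z,\dot Z,T^{-1}\nabla Z)\|^2$. Differentiate in $T$ and integrate by parts. The last term of $\mathbb E_l$ cancels the contribution of $2iT^{-1}\nabla_WZ$, and the derivative of $T^{-2}$ has a favorable sign. Apart from $\mathcal F_l$, each remaining term contains $T^{-1}$ times $W$ or a derivative $\partial_s,\nabla$ of $V_0,W,c_1$. All of these are $O(\delta)$. Hence $\partial_s\mathbb E_l\le C(\delta+T^{-1})\cN^2$.

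Adding the three steps and applying Gronwall's inequality proves the proposition.
\end{proof}

\subsection{Amplitudes}

Define
\[
u_\pm=\tfrac12(u\mp i\dot u),\qquad z_\pm=u_\pm\mp\frac{i}{4T}L_\mp u_\mp,\qquad [u]=\sum_{l\le3}\big(|\nabla^lu|+|\nabla^l\dot u|\big).
\]

\begin{lemma}\label{lem:amp}
We have $|z_\pm-u_\pm|\lesssim\delta T^{-1}[u]$ and
\begin{gather}
\big|(\partial_s\mp iT+\tfrac12L_\pm)z_\pm\big|\lesssim T^{-7/8}[u],\label{eq:z}\\
|u|+|\dot u|\lesssim\epsilon T^{C\delta}\gamma^{-2},\qquad [u]\lesssim\epsilon T^{1/4+C\delta}\gamma^{-2}.\label{eq:weight}
\end{gather}
\end{lemma}

\begin{proof}
The first bound is immediate. Since $L_0\dot u+iL_1u=i(L_+u_+-L_-u_-)$, equation \eqref{eq:u} gives
\[
(\partial_s\mp iT+\tfrac12L_\pm)u_\pm=\tfrac12L_\mp u_\mp\mp\tfrac i2T\cS.
\]
The correction in $z_\pm$ cancels $\frac12L_\mp u_\mp$. What remains is a linear combination of terms of the types
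\[
T\cS,\qquad L\cS,\qquad T^{-1}Lu_\pm,\qquad T^{-1}LLu_\pm,\qquad T^{-1}[\partial_s,L]u_\pm,
\]
with each $L\in\{L_+,L_-\}$. By \eqref{eq:P}, \eqref{eq:Amp} and Proposition \ref{prop:energy}, the first derivatives of admissible tensors in $s$ and $y$ are $O(T^{C\delta})$. With the bounds on $X$ in \eqref{eq:BA}, all these terms are $O(T^{-15/16}[u])$. This proves \eqref{eq:z}.

Let $\Xi(s)=\sup_\Hy\gamma^2(|u_+|+|u_-|)$. We interpolate on unit balls between this bound and $\|(u,\dot u)\|_{C^{24}}\lesssim\epsilon T^{C\delta}$. Since $\gamma\lesssim T$ on the support of $u$,
\[
\gamma^2[u]\lesssim\Xi+\gamma^{1/4}\Xi^{7/8}(\epsilon T^{C\delta})^{1/8}\lesssim T^{1/4}(\Xi+\epsilon T^{C\delta}).
\]
Now integrate \eqref{eq:z} for $\gamma^2|z_\pm|$ along $\cD_\pm$, using $|h_\pm|+|\cD_\pm\log\gamma|\lesssim\delta$. After absorbing $z_\pm-u_\pm$, we get
\[
\Xi(s)\lesssim\epsilon+\int_{s_0}^s(\delta+e^{-5s'/8})\Xi(s')\,\d s'.
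\]
Gronwall's inequality gives \eqref{eq:weight}.
\end{proof}

\subsection{Decay of the wave component}

\begin{lemma}\label{lem:X}
We have $T^{31/32}|X|+|\partial_sX|+|\nabla X|\lesssim\epsilon$ and $|\cG|\lesssim\epsilon^2\tau^{-1/2}\gamma^{-2}$.
\end{lemma}

\begin{proof}
Let $\sigma=\lambda-\lambda'\ge0$, and let $d$ be the distance from $y$ to $y'$. Written in the coordinates $(\lambda,y)$, the planar wave kernel gives the forward fundamental solution of \eqref{eq:XH}:
\[
\frac{e^{-\sigma/2}}{2\sqrt2\,\pi}(\cosh\sigma-\cosh d)_+^{-1/2}.
\]
The integral of $\gamma^{-1}$ over the geodesic circle of radius $d$ about $y$ is
\[
\int_0^{2\pi}\frac{\sinh d\ \d\theta}{\cosh r\cosh d-\sinh r\sinh d\cos\theta}=\frac{2\pi\sinh d}{(\cosh^2r+\sinh^2d)^{1/2}}\le2\pi.
\]
Also $\int_0^\sigma(\cosh\sigma-\cosh d)^{-1/2}\,\d d\lesssim(1+\sigma)e^{-\sigma/2}$. So the kernel maps $\gamma^{-1}L^\infty$ to $L^\infty$ with norm $O((1+\sigma)e^{-\sigma})$.

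We apply this to $X$ multiplied by a cutoff in $\lambda$ that vanishes near $\log t_0$ and equals one beyond $1+\log t_0$. The cutoff creates a source of size $O(\epsilon/\gamma)$ on a unit time interval. The relevant backward light cones stay in the bootstrap region, since $T$ is a time function. By \eqref{eq:BA}, \eqref{eq:weight} and $|\nabla u|\lesssim\epsilon T^{C\delta}$,
\[
\gamma|\cG|\lesssim\delta^2|X|+\epsilon^2\tau^{-31/32}.
\]
Therefore $\sup\tau^{31/32}|X|\lesssim\epsilon+\delta^2\sup\tau^{31/32}|X|$. This bounds $X$, and then \eqref{eq:weight} bounds $\cG$.

Finally, Proposition \ref{prop:energy} and \eqref{eq:X} show that the first and second derivatives of $X$ in $(s,y)$ are $O(\epsilon T^{C\delta})$. This suffices for $s\le s_0+1$. For larger $s$ we interpolate with the bound on $X$.
\end{proof}

\subsection{The two-fluid system}

Set
\begin{gather*}
\rho_\pm=n|z_\pm|^2,\qquad \beta_\pm=\pm V_\pm\cdot\nabla a,\qquad \psi=\epsilon^2e^{-s/4}\gamma^{-4},\\
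\tq=\Big(\cE-\frac{n}{2T}\Re(\bar u\dot u)V_1\Big)\cdot\nabla a.
\end{gather*}
These are functions of $(s,a)$, and on such functions $\cD_\pm=\partial_s\pm\beta_\pm\partial_a$. By \eqref{eq:BA} and Lemma \ref{lem:radial}, we have $0\le\rho_\pm\lesssim\delta^2$ and $|\beta_\pm|\lesssim\delta a$.

\begin{proposition}\label{prop:fluid}
We have $\tq=q+O(a\psi)$ and
\begin{align}
\cD_\pm\rho_\pm&=-\rho_\pm\dv V_\pm+O(\psi),\label{eq:rho0}\\
\partial_a\tq&=\rho_+-\rho_-+O(\psi)=\dv\cE+O(\psi),\label{eq:qa}\\
\partial_s\tq&=-\rho_+\beta_+-\rho_-\beta_-+O(a\psi),\label{eq:qs}\\
\cD_\pm\tq&=-\rho_\mp(\beta_++\beta_-)+O(a\psi).\label{eq:Dq}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{eq:weight}, $T^{-7/8}[u]^2\lesssim\psi$. This gives the first statement and $\rho_\pm=n|u_\pm|^2+O(\psi)$. Equation \eqref{eq:rho0} follows from \eqref{eq:z} and the definition of $h_\pm$. Equation \eqref{eq:qa} follows from \eqref{eq:Gauss} and $\Im(\bar u\dot u)=|u_+|^2-|u_-|^2$.

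By \eqref{eq:u},
\[
\partial_s\big(T^{-1}\Re(\bar u\dot u)\big)=|\dot u|^2-|u|^2+O(T^{-1}[u]^2).
\]
So the correction in $\tq$ replaces $|u|^2$ in \eqref{eq:Amp} by $\frac12(|u|^2+|\dot u|^2)=|u_+|^2+|u_-|^2$. The main terms add up to $-n(V_+|u_+|^2-V_-|u_-|^2)$. The errors are $O(a\psi)$, because Lemma \ref{lem:radial} gives
\[
|\partial_sV_1\cdot\nabla a|\lesssim aT^{C\delta},\qquad |\Im(\bar u\nabla u)\cdot\nabla a|\lesssim a[u]^2.
\]
This proves \eqref{eq:qs}. Combining \eqref{eq:qa} and \eqref{eq:qs} gives \eqref{eq:Dq}.
\end{proof}

\section{Pointwise estimates}\label{sec:point}

Let
\[
S=s+\epsilon^{-2},\qquad \chi=S^{-2}+e^{-s/4}.
\]
Then $\int_{s_0}^\infty\chi\,\d s\lesssim1$ and $\psi\lesssim\min\{\chi,S^{-1}\}$.

We will argue at the first point where a strict inequality fails. Such a point exists for the following reason. In the exterior region, $\rho_\pm=0$ and $\tq=Q$, and backward trajectories of $\cD_\pm$ stay in that region. So there the argument can be run on each trajectory separately. The rest of a time slab is relatively compact.

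\subsection{The electric field and the velocities}

\begin{lemma}[The velocities follow the field]\label{lem:cone}
We have $|\beta_\pm-\tq|\le2\sqrt\delta\,|\tq|+Ca\psi$.
\end{lemma}

\begin{proof}
Put $\ell_\pm=p_{\pm,r}\coth r=O(\delta)$ and $d_\pm=\kappa\beta_\pm-\tq$. Since $\kappa\beta_\pm=\pm2\pi p_{\pm,r}\sinh r$, equations \eqref{eq:P} and \eqref{eq:Dq} give
\begin{equation}\label{eq:d}
\cD_\pm d_\pm=-\frac{\omega_\pm}{\kappa}d_\pm+\ell_\pm\beta_\pm+\rho_\mp(\beta_++\beta_-)+O(a\psi).
\end{equation}
We claim that $|d_\pm|<G:=\sqrt\delta|\tq|+C_1a\psi$ for a large constant $C_1$. On the axis this is understood after division by $a$, which is harmless since $|\cD_\pm\log a|\lesssim\delta$.

The claim holds at $s_0$, where $d_\pm=q-\tq$. At a first point of equality we have $|\beta_+|+|\beta_-|\lesssim\delta^{-1/2}G$. Hence, by \eqref{eq:d} and \eqref{eq:Dq},
\[
\cD_\pm|d_\pm|\le-(1-C\sqrt\delta-C/C_1)G,\qquad \cD_\pm G\ge-(\tfrac14+C\sqrt\delta)G.
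\]
So $|d_\pm|-G$ is strictly decreasing there, which is a contradiction. The lemma follows because $\kappa=1+O(\delta)$.
\end{proof}

\begin{lemma}[Screening]\label{lem:screen}
We have
\[
-C\epsilon^2\gamma^{-3}\le\tq\le Q+C\epsilon^2\gamma^{-3},\qquad |\tq|\lesssim a/S.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:qs} and Lemma \ref{lem:cone},
\[
\partial_s\tq=-\varpi\tq+O(a\psi),\qquad \varpi\ge\tfrac12(\rho_++\rho_-).
\]
Initially $\tq=Q+O(\epsilon^2\gamma^{-3})$. Integrating at fixed $a$ gives the first statement.

Let $Z(s)=\max_\Hy|\tq|/a$. At a point where the maximum is attained, $\partial_a\tq=\tq/a$. There $\rho_++\rho_-\ge Z-C\psi$ by \eqref{eq:qa}. Since $Z\lesssim1$, we obtain almost everywhere
\[
Z'\le-\tfrac12Z^2+C\epsilon^2e^{-s/4},\qquad Z(s_0)\lesssim\epsilon^2.
\]
For $C_2\gg C_3\gg1$, the function $C_2S^{-1}-C_3\epsilon^2e^{-s/4}$ is a supersolution. Hence $Z\lesssim S^{-1}$.
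\end{proof}

Lemmas \ref{lem:radial}, \ref{lem:cone} and \ref{lem:screen}, followed by \eqref{eq:P}, give
\begin{equation}\label{eq:small}
\begin{gathered}
a^{-1}|\beta_\pm|+|p_\pm|+|\ell_\pm|+|\cE|+|\nabla f|+|\nabla\kappa|+|\nabla\omega_\pm|\lesssim S^{-1},\\
|f|+|\kappa-1|+|\omega_\pm-1|+|n-1|\lesssim S^{-2}.
\end{gathered}
\end{equation}
Let $M_\pm=\dv p_\pm=O(\delta)$ and $\alpha_\pm=1-2\ell_\pm$. We take the divergence of the first equation in \eqref{eq:P}. The curvature term is $O(S^{-2})$, as is $\nabla V_\pm-\nabla p_\pm$. Moreover, $\operatorname{tr}(\nabla p_\pm)^2=(M_\pm-\ell_\pm)^2+\ell_\pm^2$. With \eqref{eq:rho0} and \eqref{eq:qa}, we arrive at
\begin{align}
\cD_\pm\rho_\pm&=-\big(M_\pm+O(S^{-2})\big)\rho_\pm+O(\psi),\label{eq:rho}\\
\cD_\pm M_\pm&=-M_\pm^2-\alpha_\pm M_\pm+\rho_\pm-\rho_\mp+O(S^{-2}+\psi).\label{eq:M}
\end{align}

\subsection{The densities}

\begin{proposition}\label{prop:barrier}
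We have
\[
\rho_-\lesssim\epsilon^2\gamma^{-2},\qquad \rho_+\lesssim\epsilon^2\gamma^{-2}+Q\gamma^{-1}.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: The barrier.}
Let $K\ge6$ and $C_*\ge8$ be large constants. The constants $C$ in this proof do not depend on them, and $\epsilon$ is small in terms of them. Define
\[
\vartheta=K^2\epsilon^2\gamma^{-2}\exp\Big(C_*\int_{s_0}^s\chi\Big),\qquad
\Phi(\xi)=\begin{cases}1+\xi/K,&\xi\ge0,\\ (1+|\xi|)^{-1},&\xi\le0,\end{cases}
\]
and
\[
\xi_\pm=\pm\epsilon^{-2}\gamma\tq,\qquad \Theta_\pm=\vartheta\,\Phi(\xi_\pm),\qquad \eta_\pm=\frac3K\max\{\Theta_\pm-\Theta_\mp,0\}.
\]
By Lemma \ref{lem:screen}, it suffices to prove $\rho_\pm\le\Theta_\pm$. The same lemma gives $|\xi_\pm|\lesssim\gamma$. Thus $\Theta_\pm\gtrsim K^2\epsilon^2\gamma^{-3}$, while $\vartheta$, $\Theta_\pm$ and $\eta_\pm$ are $O_{K,C_*}(\epsilon^2)$.

Fix a sign and drop it from the notation. A hat will denote the quantity with the opposite sign. By Lemma \ref{lem:cone} and \eqref{eq:Dq},
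\begin{equation}\label{eq:xi}
\cD\log\gamma=b_1\xi+O(\psi),\qquad \cD\xi=b_1\xi^2-b_2\hat\rho\,\xi+O(\chi),
\end{equation}
where $0\le b_1\le\epsilon^2\gamma^{-2}\le K^{-2}\vartheta$ and $\frac53\le b_2\le3$.

\textbf{Step 2: Two inequalities.}
We claim that wherever $\hat\rho\le\hat\Theta$,
\begin{gather}
\cD\log\Theta\ge-\eta+\tfrac12C_*\chi,\label{eq:b1}\\
\Theta-\hat\rho+(\tfrac34+\eta)\cD\log\Theta-\eta-\cD\eta\ge\tfrac14C_*\chi.\label{eq:b2}
\end{gather}

\emph{Case I: $\xi<0$.} Here $\eta=0$, and \eqref{eq:xi} gives
\[
\cD\log\Theta\ge(C_*-C)\chi+\frac53\,\frac{\hat\rho|\xi|}{1+|\xi|}.
\]
This proves \eqref{eq:b1}. It also shows that the left-hand side of \eqref{eq:b2} is at least
\[
\frac38C_*\chi+\frac{\vartheta-\hat\rho(1-|\xi|/4)}{1+|\xi|}.
\]
The last fraction is nonnegative, since $0\le\hat\rho\le\vartheta(1+|\xi|/K)$.

\emph{Case II: $\xi>0$.} Here $\hat\rho\le\vartheta/(1+\xi)$ and
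\[
\eta=\frac3K\vartheta\,\Psi(\xi),\qquad \Psi(\xi)=\frac\xi K+\frac{\xi}{1+\xi}.
\]
By \eqref{eq:xi},
\[
\cD\log\Theta\ge(C_*-C)\chi-\frac{2\vartheta\xi}{K^2}-\frac{3\vartheta\xi}{K(1+\xi)}\ge(C_*-C)\chi-\eta,
\]
which proves \eqref{eq:b1}. Since $0\le\xi\Psi'\le\Psi$ and $\Psi'\le2$,
\[
\cD\eta\le\eta\big((C_*+C)\chi-2b_1\xi+b_1\xi\big)+C\vartheta\chi\le\chi.
\]
Finally, $\Theta-\hat\rho\ge K\eta/3\ge2\eta$. These three bounds give \eqref{eq:b2}.

At $\xi=0$ we have $\cD\xi=O(\chi)$, and both inequalities hold for one-sided derivatives.

\textbf{Step 3: The invariant region.}
Put
\[
R=\rho/\Theta,\qquad G=\tfrac34+M-(\tfrac34+\eta)R.
\]
We show that $R<1$ and $G>0$ for both signs. For large $K$ we have $R\le\frac12$ at $s_0$, so both inequalities hold initially. Consider a first point where one of them fails. There \eqref{eq:b1} and \eqref{eq:b2} apply. Since $\psi/\Theta\lesssim\chi$, equation \eqref{eq:rho} gives
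\[
\cD R=-(M+\cD\log\Theta)R+O(\chi).
\]

Suppose that $R=1$. Then $G\ge0$ means $M\ge\eta$. By \eqref{eq:b1}, $\cD R\le(C-\frac12C_*)\chi<0$, which is a contradiction.

Suppose that $G=0$. Then $M=R\eta-\frac34(1-R)$. Since $M$ and $\eta$ are small, $R\ge\frac12$. When we compute $\cD G$ from \eqref{eq:M}, the terms $M^2$ cancel, and we find
\begin{align*}
\cD G={}&(1-R)\big[\tfrac34(\alpha-\tfrac34)-\hat\rho\big]\\
&+R\big[\Theta-\hat\rho+(\tfrac34+\eta)\cD\log\Theta-(\alpha-\tfrac34)\eta-\cD\eta\big]+O(\chi).
\end{align*}
The first bracket is positive. The second is at least $\frac14C_*\chi$ by \eqref{eq:b2}. Thus $\cD G>0$ for large $C_*$, which is again a contradiction.
\end{proof}

\subsection{Improved bounds}

\begin{proposition}\label{prop:close}
The bounds \eqref{eq:BA} hold with $C\epsilon$ in place of $\delta$. Consequently, all estimates of Sections \ref{sec:energy} and \ref{sec:point} hold in the whole region $\tau\ge t_0$.
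\end{proposition}

\begin{proof}
By Proposition \ref{prop:barrier}, $\gamma\rho_\pm\lesssim\epsilon^2$. With Lemma \ref{lem:amp}, this improves the second line of \eqref{eq:BA}. Lemma \ref{lem:X} improves the third line.

Equation \eqref{eq:M} now reads $\cD_\pm M_\pm=-(\alpha_\pm+M_\pm)M_\pm+O(\epsilon^2)$, with $\alpha_\pm+M_\pm\ge\frac12$. Hence $|M_\pm|\lesssim\epsilon$. We also have $|\dv\cE|+|q|/a\lesssim\epsilon^2$. Lemma \ref{lem:radial} and \eqref{eq:small} then improve the first line. So $s_*=\infty$. Since $f$ is bounded, the level sets of $T$ cover the region $\tau\ge t_0$.
\end{proof}

\section{Sharp decay and asymptotics}\label{sec:asym}

We have $t|\phi|=\gamma|u_++u_-|$. Lemma \ref{lem:amp} and the bound on $\rho_-$ therefore give
\begin{equation}\label{eq:phi}
t|\phi|=\gamma\sqrt{\rho_+/n}+O(\epsilon).
\end{equation}

\subsection{The region ahead of the charge}

\begin{lemma}\label{lem:outer}
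There is $C_0\ge1$ such that, wherever $\gamma\ge C_0Qs$,
\[
\rho_+\lesssim\epsilon^2\gamma^{-2},\qquad |\tq-Q|\lesssim\epsilon^2\gamma^{-1}.
\]
\end{lemma}

\begin{proof}
Consider a point with $\gamma=\gamma_*\ge C_0Qs$. If $Q\gamma_*\le\epsilon^2$, the first bound is contained in Proposition \ref{prop:barrier}. Otherwise, follow the trajectory of $\cD_+$ backward. As long as $\gamma_*/2\le\gamma\le2\gamma_*$, Lemmas \ref{lem:cone} and \ref{lem:screen} give
\[
|\cD_+\gamma|\lesssim Q+\epsilon^2\gamma_*^{-3}\lesssim Q.
\]
For large $C_0$, the trajectory therefore stays in this range down to $s_0$. Along it,
\[
\int\rho_-\lesssim\epsilon^2s\gamma_*^{-2}\le Qs/\gamma_*\le1.
\]
By \eqref{eq:M}, the function $Y=\max\{-M_+,0\}$ satisfies $\cD_+Y\le-\frac12Y+\rho_-+C\chi$. So $\int Y\lesssim1$, and \eqref{eq:rho} yields $\rho_+\lesssim\epsilon^2\gamma_*^{-4}$.

The second bound follows by integrating \eqref{eq:qa} from $a$ to infinity.
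\end{proof}

\subsection{The rarefaction wave}

In this subsection the solution is fixed, and constants may depend on it.

\begin{proposition}\label{prop:wave}
Let $s_\nu\to\infty$ and $a_\nu/s_\nu\to\zeta\in[0,\infty]$. At the points $(s_\nu,a_\nu)$,
\[
q\to\min\{\zeta,Q\},\qquad
\limsup_{\nu\to\infty}\frac{\gamma^2\rho_+}{s}\le\begin{cases}(\zeta/2\pi)^2,&\zeta\le Q,\\ 0,&\zeta>Q.\end{cases}
\]
\end{proposition}

\begin{proof}
For $\zeta=0$ this follows from Lemma \ref{lem:screen} and Proposition \ref{prop:barrier}. For $\zeta=\infty$ it follows from Lemma \ref{lem:outer}.

Let $0<\zeta<\infty$. We follow the trajectory of $\cD_+$ backward from $(s_\nu,a_\nu)$, and parametrize it by $\sigma=s/s_\nu$. All estimates below are locally uniform in $\sigma\in(0,1]$. It suffices to prove the conclusions along a subsequence.

\textbf{Step 1: The trajectory.}
By \eqref{eq:small}, $|\cD_+\log a|\lesssim1/s$, so $a\simeq s_\nu$. Proposition \ref{prop:barrier} gives $\rho_-=O(s_\nu^{-2})$ and $\rho_+=O(s_\nu^{-1})$. The damped equations \eqref{eq:d} and \eqref{eq:M} then give $d_+=O(s_\nu^{-1})$ and $M_+=O(s_\nu^{-1})$.

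By \eqref{eq:Dq}, $\cD_+\tq=O(s_\nu^{-2})$. Along a subsequence, $\tq$ thus converges on the trajectory to a constant $q_*\in[0,Q]$. Since $\cD_+a=\beta_+=\tq+O(s_\nu^{-1})$,
\[
a/s_\nu\to\zeta-(1-\sigma)q_*.
\]
The limit is nonnegative for all $\sigma\in(0,1]$, so $q_*\le\zeta$. If $q_*<\zeta$, then for small $\sigma$ the trajectory lies in the region of Lemma \ref{lem:outer}, and so $q_*=Q$. In both cases, $q_*=\min\{\zeta,Q\}$.

\textbf{Step 2: The density.}
Let $Y=\rho_+/(1+M_+)$. By \eqref{eq:rho} and \eqref{eq:M},
\[
\cD_+Y=-Y^2+\frac{\rho_+\big((\alpha_+-1)M_++\rho_-\big)}{(1+M_+)^2}+O(s_\nu^{-3})=-Y^2+O(s_\nu^{-3}).
\]
Along a subsequence, $s_\nu Y$ converges to a nonnegative solution of $Y_*'=-Y_*^2$ on $(0,1]$. Such a solution either vanishes identically or equals $(\sigma+c)^{-1}$ with $c\ge0$. So $Y_*(1)\le1$.

If $\zeta>Q$, then $q_*<\zeta$, and Lemma \ref{lem:outer} gives $Y_*=0$ for small $\sigma$. In this case $Y_*(1)=0$. Since $\gamma/s\to\zeta/2\pi$ at $\sigma=1$, the proposition follows.
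\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:3}]
By \eqref{eq:XH}, Lemma \ref{lem:X} and \eqref{eq:supp}, we have $|\Box A^\perp_j|\lesssim\epsilon^2t^{-9/4}$. This source is supported in $|x|\le t$, so its $L^2$ norm is $O(\epsilon^2t^{-5/4})$. Duhamel's formula gives the linear scattering of $A^\perp$. In particular $\|B\|+\|E_{\rm ang}\|$ is bounded, and Theorem \ref{thm:1}(ii) completes the proof of (i).

In the region $|x|\le t-1$ we have $s=\log t-\log\gamma+o(1)$, and $s\simeq\log t$ by \eqref{eq:supp}. Recall that $\zeta=2\pi\gamma/\log t$. Along any sequence of points in this region with $t\to\infty$, the quantities $\zeta$ and $a/s$ have the same limit points in $[0,\infty]$. So Proposition \ref{prop:wave} gives (ii) there. For $t-1\le|x|<t$, we have $q=Q$ and $\zeta\to\infty$. This proves (ii).

Let $I=[\zeta_1,\zeta_2]\subset(0,\infty)$ and $\Pi_t(\zeta)=|u|^2\log t$. By \eqref{eq:phi} and Proposition \ref{prop:barrier}, the function $\Pi_t$ is bounded on $I$ and equals $\rho_+\log t+o(1)$ there. Proposition \ref{prop:wave} gives
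\begin{equation}\label{eq:Pi}
\limsup_{t\to\infty}\Pi_t(\zeta)\le\mathbf 1_{(0,Q]}(\zeta).
\end{equation}
A slice of constant $t$ is the curve $s+f=\log t-\log\gamma$. For $\zeta\in I$, it satisfies $\d s/\d a=O(\gamma^{-1})$. By \eqref{eq:qa} and \eqref{eq:qs}, along this curve $\d\tq/\d a=\rho_++O(\gamma^{-2})$. Since $\d a=\log t\,\d\zeta$, part (ii) yields
\[
\int_I\Pi_t\,\d\zeta\to\min\{\zeta_2,Q\}-\min\{\zeta_1,Q\}=\int_I\mathbf 1_{(0,Q)}\,\d\zeta.
\]
By \eqref{eq:Pi} and dominated convergence, the positive part of $\Pi_t-\mathbf 1_{(0,Q)}$ tends to zero in $L^1(I)$. Hence so does the negative part, which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Proposition \ref{prop:barrier} and Lemma \ref{lem:outer} give $\gamma^2\rho_+\lesssim\epsilon^2+Q^2s$. With \eqref{eq:phi}, this is \eqref{eq:decay}.

Next, apply Proposition \ref{prop:wave} at points where $|\phi(t,\cdot)|$ is maximal. Since $n\to1$ and $s\le\log t+o(1)$, we obtain
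\[
\limsup_{t\to\infty}\frac{t}{\sqrt{\log t}}\|\phi(t)\|_{L^\infty}\le\frac{Q}{2\pi}.
\]
For $Q>0$, note that $t^2|\phi|^2/\log t=(\zeta/2\pi)^2\Pi_t(\zeta)$. Theorem \ref{thm:3}(iii) on an interval $[\zeta_1,Q]$ shows that the lower limit is at least $\zeta_1/2\pi$. Letting $\zeta_1\uparrow Q$ proves \eqref{eq:limit}.
\end{proof}

\end{document}
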